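\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\plane}{\mathbb{A}^2}
\newcommand{\hilb}{(\plane)^{[n]}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\taut}{\cO^{[n]}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf #1:}\par\nopagebreak}
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}
\title{On the global generation of the tautological bundle on the Hilbert scheme of points of the affine plane}
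\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\small We give $2n$ explicit polynomials which span the quotient of $\C[x,y]$ by every ideal of colength $n$, and hence interpolate at any $n$ points of $\C^2$. At least $2n-1$ polynomials are needed; the known constructions use about $3n$.}

\section{Introduction}

Let $R=\C[x,y]$ and $\plane=\Spec R$. For $n\ge1$, the ideals $I\subset R$ of colength $n$ are the points of the Hilbert scheme $\hilb$, a smooth variety of dimension $2n$. The tautological bundle $\taut$ is the vector bundle of rank $n$ whose fibre at $I$ is $R/I$. Every polynomial defines a section of it.

A vector subspace $V\subset R$ {\em generates} $\taut$ if the map
\begin{equation}\label{eq:ev}
V\longrightarrow R/I
\end{equation}
is surjective for all $I\in\hilb$. It is {\em $n$-interpolating} if (\ref{eq:ev}) is surjective for the radical ideals, that is, if the elements of $V$ take arbitrary values at any $n$ distinct points. A basis of such a space is called a polynomial {\em $n$-regular map}. We study the integers
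$$i(n)\le e(n),$$
where $i(n)$ is the least dimension of an $n$-interpolating space and $e(n)$ is the least dimension of a space generating $\taut$. In one variable both would equal $n$. In several variables this is the polynomial form of the interpolation problem of Chebyshev, Haar and Borsuk (\cite{Sh}, \cite{BJJM}, \cite{MM}).

A dimension count shows that $3n$ general polynomials of large degree generate $\taut$. For $n\ge6$, no fewer than $3n-1$ general polynomials are $n$-interpolating (\cite[\S1]{MM}). Weighted homogeneous examples give $i(n)=2n-1$ for $n\le5$ (\cite[\S1.2]{BJJM}, \cite[\S3]{MM}). For larger $n$ the known constructions give
\begin{equation}\label{eq:known}
e(n)\le 3n,\qquad i(n)\le\binom{n-1}{2}+3 .
\end{equation}
For continuous functions much more is known. Buczy\'nski, Januszkiewicz, Jelisiejew and Micha{\l}ek \cite{BJJM} construct continuous $n$-regular maps $\C^2\to\C^{2n-1}$, and this is optimal for $n$ prime (\cite{BCLZ}). They obtain polynomials which interpolate on a small ball, and compose them with a homeomorphism from $\C^2$ to that ball. Micha{\l}ek and Miller \cite[\S\S1, 4]{MM} ask for sharper bounds for polynomial maps, and whether polynomial maps can be less efficient than continuous ones.

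\medskip
We determine $i(n)$ and $e(n)$ up to one unit, for every $n$. The polynomials that we use come from the first Painlev\'e equation $x''=6x^2+t$. On $\C[x,y,t]$ put
$$H=\tfrac12y^2-2x^3-tx,\qquad
\partial=y\frac{\partial}{\partial x}+(6x^2+t)\frac{\partial}{\partial y}+\frac{\partial}{\partial t},$$
and define
\begin{equation}\label{eq:rec}
P_0=1,\qquad P_{j+1}=\partial P_j+HP_j .
\end{equation}
Since $\partial H=-x$, the sequence begins with
$$1,\quad H,\quad H^2-x,\quad H^3-3xH-y,\quad H^4-6xH^2-4yH-3x^2-t .$$
Throughout the paper we fix $t_0\in\C$, for instance $t_0=0$, and we set $f_j=P_j(x,y,t_0)\in R$.

\begin{theorem}[generation]\label{thm:main}
The polynomials $f_0,\dots,f_{2n-1}$ span $R/I$ for every ideal $I$ of colength $n$. We have
$$2n-1\le i(n)\le e(n)\le 2n .$$
\end{theorem}

We do not decide between the two values for $n\ge6$.

For $I\in\hilb$, let $p_1<\dots<p_n$ be the indices $p$ such that $f_p$ is not a linear combination of $f_0,\dots,f_{p-1}$ modulo $I$. Define the {\em weight} of $I$ by
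$$w(I)=\sum_{i=1}^n(p_i-i+1).$$
Theorem \ref{thm:main} says that the last term of this sum is at most $n$. The same bound holds for the whole sum.

\begin{theorem}[weight]\label{thm:weight}
We have $w(I)\le n$ for every $I\in\hilb$. For $n\ge2$ there is a radical ideal $I$ with $p_n=2n-1$, hence with $w(I)=n$.
\end{theorem}

This has two consequences.

\begin{cor}\label{cor:det}
The line bundle $\det\taut$ on $\hilb$ is generated by $n+1$ global sections. At least $n$ are needed.
\end{cor}

\begin{cor}\label{cor:tau}
Let $x_1,\dots,x_n$ be distinct solutions of $x''=6x^2+t$, holomorphic near $t_0$. Let $\tau_i$ be a tau function of $x_i$, that is, a nonzero solution of $\tau_i'=H(x_i,x_i',t)\tau_i$. At $t_0$, the Wronskian of $\tau_1,\dots,\tau_n$ vanishes to order at most $n$, and every nontrivial linear combination of them vanishes to order at most $2n-1$. Both bounds are attained for $n\ge2$.
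\end{cor}

The proofs proceed as follows. On a K3 surface of Picard number one, an ample generator with $2n$ sections separates all subschemes of length $n$ (see \cite{Kn}). We use a compactification $S$ of $\plane$ with a similar behaviour, namely Okamoto's surface for the first Painlev\'e equation (\cite{Ok}, \cite{Sa}). Its boundary consists of an anticanonical divisor $D$ and an exceptional curve $\Theta$. In Section \ref{sec:surface} we construct $S$ and show that $f_0,\dots,f_j$ is a basis of the sections of
$$L_j=\cO_S(\Theta+jD).$$
These are degenerate forms of the Du Val linear systems, whose general members were proved to be Brill--Noether--Petri general by Arbarello, Bruno, Farkas and Sacc\`a \cite{ABFS}.

We then apply the vector bundle method of Lazarsfeld \cite{La} and Reider \cite{Re}, which is also the method of \cite{Kn} and \cite{ABFS}. Linear forms on $R/I$ which vanish on the first $f_j$ define an extension $E$ of a twisted ideal sheaf by line bundles. The surface $S\setminus\supp D$ has no complete curve and no nonconstant function. We show in Section \ref{sec:ext} that this forces $\chi(E,E)\le1$. In Section \ref{sec:weight} we compute $\chi(E,E)$ and obtain:

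\begin{theorem}\label{thm:key}
Let $I$ have colength $n$, and let $\varphi_1,\dots,\varphi_b$ be linearly independent linear forms on $R/I$. Let $q_1,\dots,q_b\ge0$ be integers such that $\varphi_i(f_j)=0$ for $j<q_i$. Then
$$\sum_{i=1}^b(q_i-n+i)\le n .$$
\end{theorem}

The cases $b=1$ and $b=n$ give the upper bounds in Theorems \ref{thm:main} and \ref{thm:weight}. Section \ref{sec:lower} contains the lower bounds and the proofs of the corollaries.

\medskip
Let now $r\ge1$, and let $e_r(n)$ be the least dimension of a subspace of $R^{\oplus r}$ which generates $(\taut)^{\oplus r}$. Such a space defines an $n$-regular map from $\C^2$ to a Grassmannian of $r$-planes. These maps were studied by Jelisiejew and Keneshlou \cite{JK}, whose construction again passes through a small ball. In Section \ref{sec:rank} we prove:

\begin{theorem}[general $r$]\label{thm:rank}
For all $r,n\ge1$ we have $(r+1)n-1\le e_r(n)\le(r+1)n$.
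\end{theorem}

\section{The surface $S$ and the computation of $\HH^0(S,L_j)$}\label{sec:surface}

This section proves the following proposition. The surface, and the absence of functions in (ii), are known (\cite{Ok}, \cite{Sa}, \cite{STT}). We give a direct construction, since we need coordinates for (iii). The sheaves $\cO(a\Theta+jD)$ are regarded as sheaves of rational functions, so all of them restrict to $\cO$ on $\plane$.

\begin{prop}\label{prop:S}
There exist a smooth projective surface $S\supset\plane$, an effective divisor $D$, and a smooth rational curve $\Theta\not\subset\supp D$, with $S\setminus\plane=\supp D\cup\Theta$ and the following properties. Put $X=S\setminus\supp D$.
\begin{itemize}
\item[\rm(i)] The divisor of $dx\wedge dy$ is $-D$. We have $D\cdot C=0$ for every component $C$ of $D$, so that $D$ is nef and $D^2=0$. Moreover $D\cdot\Theta=1$ and $\Theta^2=-1$.
\item[\rm(ii)] We have $\HH^0(X,\cO)=\C$. An effective divisor $C$ on $S$ with $C\cdot D=0$ is supported on $D$.
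\item[\rm(iii)] For $j\ge0$, the polynomials $f_0,\dots,f_j$ form a basis of $\HH^0(S,L_j)$, and the sheaves $L_j$ and $\cO(jD)$ have no higher cohomology. For $j<0$ we have $\HH^0(S,L_j)=0$.
\item[\rm(iv)] For $j\ge0$, the space $\HH^1(S,\cO(jD-\Theta))$ has dimension $j$, and its restriction map to $\HH^1(X,\cO(-\Theta))$ is injective.
\end{itemize}
\end{prop}

We identify $\omega_S$ with $\cO(-D)$ by means of $dx\wedge dy$. Since $S$ is rational, (i) and the Riemann--Roch formula give, for every integer $j$,
\begin{equation}\label{eq:RR}
\chi(\cO(jD))=1,\qquad\chi(L_j)=j+1,\qquad\chi(\cO(jD-\Theta))=-j .
\end{equation}

\pf{Proof of Proposition \ref{prop:S}}
Let $S_0$ be the surface
$$\eta^2=4\xi^3+2t_0\,\xi z^4+2hz^5$$
in the weighted projective space $\PP(1,1,2,3)$ with coordinates $(z:h:\xi:\eta)$. The functions $x=\xi/z^2$ and $y=\eta/z^3$ identify the open set $z\ne0$ with $\plane$. On this set $h/z=H(x,y,t_0)$. Its complement is the integral curve $\Gamma_0=\{z=0\}$.

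The only point of $\Gamma_0$ with $\xi=0$ is $\kappa=(0:1:0:0)$. In the chart $h=1$ the surface has equation $\eta^2=4\xi^3+2z^5+2t_0\xi z^4$. Thus $\kappa$ is a rational double point of type $E_8$. Near $\kappa$ the curve $\Gamma_0$ is a Cartier divisor with an ordinary cusp.

To describe the other points of $\Gamma_0$, set $\xi=1$ and write $u$ for $z$. The open set $\xi\neq0$ is the quotient of the affine surface $\eta^2=4+2t_0u^4+2hu^5$ by the free action of $\pm1$. We work near the line $u=0$, $\eta=-2$, which maps isomorphically onto $\Gamma_0\setminus\{\kappa\}$. Along this curve $S_0$ is smooth, $(u,h)$ are \'etale coordinates, and
\begin{equation}\label{eq:chart}
x=u^{-2},\qquad y=\eta u^{-3},\qquad H=\frac hu,\qquad
dx\wedge dy=\frac{dx\wedge dH}{y}=-\frac{2\,du\wedge dh}{u\,\eta}.
\end{equation}
The normalization of $\Gamma_0$ is the projective line with coordinate $h$. The cusp lies at $h=\infty$, and its maximal ideal is generated by $h^{-2}$ and $h^{-3}$.

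Let $o$ and $o'$ be the points $h=0$ and $h=1$ of $\Gamma_0$. The function $H$ has polar divisor $\Gamma_0$, and its divisor of zeros meets $\Gamma_0$ only at $o$, transversally. Hence $\cO(\Gamma_0)|_{\Gamma_0}=\cO_{\Gamma_0}(o)$.

Let $S_1$ be the blow-up of $S_0$ at $o'$, with exceptional curve $\Theta$, and let $\Gamma\simeq\Gamma_0$ be the strict transform of $\Gamma_0$. It is a Cartier divisor, and
\begin{equation}\label{eq:normal}
\cO(\Gamma)|_\Gamma=\cO_\Gamma(o-o').
\end{equation}
Along $\Theta\setminus\Gamma$ we have \'etale coordinates $(u,v)$, where $h=1+uv$, and $\Theta$ is given by $u=0$. Finally let $\pi:S\to S_1$ be the minimal resolution of $\kappa$, and put $D=\pi^*\Gamma$. Then $X=S_1\setminus\Gamma$.

\smallskip
(i) By (\ref{eq:chart}), the form $dx\wedge dy$ has a simple pole along $\Gamma$. Along $\Theta$ it equals $-2\,du\wedge dv/\eta$. Its divisor on $S_1$ is therefore $-\Gamma$. The resolution $\pi$ is crepant, so its divisor on $S$ is $-D$. The intersection numbers follow from (\ref{eq:normal}) and the projection formula.

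\smallskip
(ii) A nonconstant regular function on $X$ has a pole along $\Gamma$, of exact order $m\ge1$. By (\ref{eq:normal}) it gives a nonzero section of $\cO_\Gamma(mo-mo')$. As a rational function on $\Gamma$, this section must be a multiple of
$$(1-h^{-1})^m=1-mh^{-1}+\cdots .$$
This function is not regular at the cusp. Hence $\HH^0(X,\cO)=\C$.

Suppose that $C$ is an irreducible curve, not contained in $\supp D$, with $C\cdot D=0$. Then $C\ne\Theta$, so $C$ meets $\plane$, where it has an equation $g\in R$. Write $\dv g=C+a\Theta+B$ with $B$ supported on $D$. Intersecting with $D$ gives $a=0$. Thus $g$ is a nonconstant regular function on $X$, which is impossible. Since $D$ is nef, this proves (ii).

\smallskip
(iii) Give $t,H,x,y$ the degrees $0,1,2,3$. We have $\partial H=-x$, $\partial x=y$ and $\partial y=6x^2+t$. By induction, $P_j$ can be written as a polynomial of degree at most $j$ in $t,H,x,y$. Hence $f_j$ is a section of $\cO(j\Gamma_0)$ on $S_0$. The pull-back of $\Gamma_0$ to $S$ is $D+\Theta$, so $\dv f_j\ge-j(D+\Theta)$. We use:

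\begin{lemma}\label{lem:pole}
Each $f_j$ has at most a simple pole along $\Theta$.
\end{lemma}

It follows that $f_0,\dots,f_j$ are sections of $L_j$. They are linearly independent, because $f_j$ has degree exactly $2j$ in $y$ by (\ref{eq:rec}).

For $j\ge0$ the divisor $\Theta+(j+1)D$ has intersection $j$ with $\Theta$ and self-intersection $2j+1$, so it is nef and big. By the Kawamata--Viehweg theorem, $L_j=\omega_S(\Theta+(j+1)D)$ has no higher cohomology. Then $h^0(L_j)=j+1$ by (\ref{eq:RR}). In particular the sections of $L_0$ are the constants, so $L_j$ has no nonzero section for $j<0$.

For $j\ge0$ we have $h^0(\cO(jD))=1$ by (ii), and $h^2(\cO(jD))=0$ by duality. Then $h^1(\cO(jD))=0$ by (\ref{eq:RR}).

\smallskip
(iv) The sheaf $\cO(jD-\Theta)$ has no nonzero section, since its intersection with $D$ is $-1$. Its $\HH^2$ is dual to $\HH^0(L_{-j-1})=0$. So $h^1=j$ by (\ref{eq:RR}).

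The singularity $\kappa$ is rational, so $\pi_*\cO_D=\cO_\Gamma$. For every $j$ it follows that
$$\HH^0(D,\cO_D(jD-\Theta))=\HH^0(\Gamma,\cO_\Gamma(j\Gamma-\Theta))=0,$$
as $\Gamma$ is integral and the line bundle has degree $-1$. The maps
$$\HH^1(S,\cO(jD-\Theta))\to\HH^1(S,\cO((j+1)D-\Theta))$$
are therefore injective. Their direct limit is $\HH^1(X,\cO(-\Theta))$.
\eop

\pf{Proof of Lemma \ref{lem:pole}}
We keep $t$ as a variable. In $A=\C[v,t][[u]]$ put
$$\rho=\Bigl(1+\tfrac12tu^4+\tfrac12(1+uv)u^5\Bigr)^{1/2}\in1+u^4A .$$
Map $\C[x,y,t]$ to $A[u^{-1}]$ by $x=u^{-2}$, $y=-2\rho u^{-3}$. Then $H=u^{-1}+v$. For $t=t_0$ this is the Laurent expansion along $\Theta$ given by (\ref{eq:chart}). It suffices to show that $P_j\in u^{-1}A$.

The derivation
$$\tilde\partial=\rho\frac{\partial}{\partial u}+\frac{\rho-1}{u^2}\frac{\partial}{\partial v}+\frac{\partial}{\partial t}$$
preserves $A$. It satisfies $\tilde\partial t=1$, $\tilde\partial x=y$ and $\tilde\partial H=-x$. Applying it to the definition of $H$ gives $y\,\tilde\partial y=y(6x^2+t)$, so $\tilde\partial y=6x^2+t$. Thus $\tilde\partial$ extends $\partial$. For $g\in A$ we find
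$$(\tilde\partial+H)\Bigl(\frac gu\Bigr)=\frac{\tilde\partial g+vg}{u}+\frac{1-\rho}{u^2}\,g\in u^{-1}A .$$
We conclude by induction from (\ref{eq:rec}).
\eop

\section{Extensions on $S$}\label{sec:ext}

For coherent sheaves on $S$ we write
$$\deg E=c_1(E)\cdot D,\qquad\chi(E,E')=\sum_i(-1)^i\dim\Ext^i(E,E').$$
The degree is additive and is unchanged by twisting with $\cO(D)$. It is nonnegative on torsion sheaves, because $D$ is nef. In this section we bound $\chi(E,E)$ for the sheaves that we shall need.

Let $Z\subset\plane$ be a finite subscheme, possibly empty, with ideal sheaf $\cI_Z\subset\cO_S$. Given integers $m_1,\dots,m_b$, consider an extension
\begin{equation}\label{eq:ext}
0\to T=\bigoplus_{i=1}^b\cO(m_iD)\to E\to\cI_Z(\Theta)\to0,
\end{equation}
with classes $\epsilon_i\in\Ext^1(\cI_Z(\Theta),\cO(m_iD))$. The sheaf $E$ is torsion-free, of rank $b+1$ and degree $1$. The restrictions $\epsilon_i|_X$ all belong to the same vector space $\Ext^1_X(\cI_Z(\Theta),\cO)$.

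\begin{prop}\label{prop:stable}
Assume that the classes $\epsilon_i|_X$ are linearly independent over $\C$. Then every nonzero torsion-free quotient of $E$ has degree at least $1$, and $\chi(E,E)\le1$.
\end{prop}

\pf{Proof}
Let $Q$ be a nonzero torsion-free quotient of $E$, and suppose that $\deg Q\le0$. Let $T'$ be the image of $T$ in $Q$. Choose a set $J$ of $\rk T'$ indices such that $T_J=\bigoplus_{i\in J}\cO(m_iD)$ maps injectively to $Q$. Then $T'/T_J$ is a torsion sheaf, so $\deg T'\ge0$.

The sheaf $Q/T'$ is a quotient of $\cI_Z(\Theta)$. If it had rank one it would equal $\cI_Z(\Theta)$, and we would have $\deg Q\ge1$. Hence $\rk Q=|J|$, and $T_J\to Q^{\vee\vee}$ is an injective map of vector bundles of the same rank. Its determinant vanishes on an effective divisor $C$ with $0\le C\cdot D=\deg Q\le0$. By Proposition \ref{prop:S}(ii), $C$ is supported on $D$. Therefore $T_J\to Q$ is an isomorphism over $X$.

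Projecting onto one summand of $T_J$, we obtain a map $E|_X\to\cO_X$ whose restriction to $T|_X=\cO_X^{\oplus b}$ is nonzero. Since $\HH^0(X,\cO)=\C$, this restriction is given by constants $c_1,\dots,c_b$. The fact that it extends to $E|_X$ means that $\sum c_i\,\epsilon_i|_X=0$. This contradicts the hypothesis and proves the first assertion.

Let $E'\subset E$ be a subsheaf of smaller rank. The quotient of $E/E'$ by its torsion has degree at least $1$. So $\deg(E/E')\ge1$ and $\deg E'\le0$. The second assertion now follows from the next lemma, with $c=0$.
\eop

\begin{lemma}\label{lem:simple}
Let $E\neq0$ be a torsion-free sheaf on $S$, and let $c$ be an integer. Assume that, in every rank strictly between $0$ and $\rk E$, the subsheaves of $E$ have degree at most $c$ and the torsion-free quotients of $E$ have degree greater than $c$. Then $\chi(E,E)\le1$.
\end{lemma}

\pf{Proof}
The image of a nonzero endomorphism of $E$ is both a subsheaf and a torsion-free quotient. It therefore has full rank, and the endomorphism is injective. Thus $\Hom(E,E)$ is a finite-dimensional $\C$-algebra without zero divisors, so it equals $\C$.

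By Serre duality $\Ext^2(E,E)$ is dual to $\Hom(E,E(-D))$. An element of this space is a scalar which maps $E$ into $E(-D)$, so it is zero. Hence $\chi(E,E)=1-\dim\Ext^1(E,E)\le1$.
\eop

\section{The bound for $w(I)$}\label{sec:weight}

We deduce Theorem \ref{thm:key} from Proposition \ref{prop:stable}. We first compute the Euler characteristic.

\begin{lemma}\label{lem:chi}
If $Z$ has length $n\ge0$, the sheaf $E$ of (\ref{eq:ext}) satisfies
$$\chi(E,E)=1-2n+2\sum_{i=1}^b(i-m_i-n).$$
\end{lemma}

\pf{Proof}
By (\ref{eq:RR}) and Serre duality we have
\begin{align*}
\chi(\cO(m_iD),\cO(m_jD))&=1,\\
\chi(\cI_Z(\Theta),\cI_Z(\Theta))&=1-2n,\\
\chi(\cO(m_iD),\cI_Z(\Theta))&=\chi(L_{-m_i})-n=1-m_i-n,\\
\chi(\cI_Z(\Theta),\cO(m_iD))&=\chi(L_{-m_i-1})-n=-m_i-n.
\end{align*}
The sum over all pairs is $b^2+b+1-2n-2\sum(m_i+n)$, and $b^2+b=2\sum i$.
\eop

\pf{Proof of Theorem \ref{thm:key}}
Let $Z\subset\plane$ be the subscheme defined by $I$. Fix $i$ and put $L=L_{q_i-1}$. The sequence $0\to\cI_Z\otimes L\to L\to\cO_Z\to0$ gives an exact sequence
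\begin{equation}\label{eq:serre}
\Ext^1(\cI_Z\otimes L,\omega_S)\stackrel{\delta}{\longrightarrow}\Ext^2(\cO_Z,\omega_S)\longrightarrow\Ext^2(L,\omega_S).
\end{equation}
Serre duality identifies the middle term with $(R/I)^*$, and the second map with the transpose of the restriction $\HH^0(L)\to R/I$. By Proposition \ref{prop:S}(iii), the space $\HH^0(L)$ is spanned by the $f_j$ with $j<q_i$. So $\varphi_i$ lies in the kernel of the second map. Choose
$$\epsilon_i\in\Ext^1(\cI_Z\otimes L,\omega_S)=\Ext^1(\cI_Z(\Theta),\cO(-q_iD))$$
with $\delta(\epsilon_i)=\varphi_i$.

Now restrict to $\plane$. All the $\epsilon_i$ restrict to elements of $\Ext^1_R(I,R)$, and all the maps $\delta$ restrict to the connecting map $\Ext^1_R(I,R)\to\Ext^2_R(R/I,R)$. The restriction
$$\Ext^2(\cO_Z,\omega_S)\to\Ext^2_R(R/I,R)$$
is an isomorphism, since $Z\subset\plane$. The $\varphi_i$ are linearly independent. Hence the $\epsilon_i$ are linearly independent on $\plane$, and therefore on $X$.

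Proposition \ref{prop:stable} applies to the extension (\ref{eq:ext}) defined by these classes, with $m_i=-q_i$. By Lemma \ref{lem:chi},
$$1-2n+2\sum_{i=1}^b(q_i-n+i)\le1,$$
which is the required inequality.
\eop

\pf{Proof of the upper bounds in Theorems \ref{thm:main} and \ref{thm:weight}}
Suppose that $f_0,\dots,f_{2n-1}$ do not span $R/I$. Then a nonzero linear form on $R/I$ vanishes on them. Theorem \ref{thm:key}, with $b=1$ and $q_1=2n$, gives $n+1\le n$. So these polynomials span $R/I$, and $e(n)\le2n$.

The classes of $f_{p_1},\dots,f_{p_n}$ form a basis of $R/I$. Let $\varphi_1,\dots,\varphi_n$ be the dual basis. For $j<p_i$, the class of $f_j$ lies in the span of $f_{p_1},\dots,f_{p_{i-1}}$, so $\varphi_i(f_j)=0$. Theorem \ref{thm:key}, with $b=n$ and $q_i=p_i$, gives
$$w(I)=\sum_{i=1}^np_i-\binom n2=\sum_{i=1}^n(p_i-n+i)\le n.$$
\eop

\section{Lower bounds and the case $w(I)=n$}\label{sec:lower}

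The next two propositions complete the proofs of Theorems \ref{thm:main} and \ref{thm:weight}.

\begin{prop}\label{prop:krull}
We have $i(n)\ge2n-1$.
\end{prop}

\pf{Proof}
Let $V$ be $n$-interpolating. Consider the open set $U$ of points $(c_1,\dots,c_n,a_1,\dots,a_n)$ of $\C^n\times(\plane)^n$ such that no nonempty proper subfamily of the $c_i$ has sum zero. Let $W\subset U$ be the closed set defined by
$$\sum_{i=1}^nc_i\,g(a_i)=0\qquad\text{for all }g\in V.$$
Group together the indices for which the points $a_i$ coincide. The space $V$ interpolates at any $n$ or fewer distinct points, so the equations say that the $c_i$ have sum zero in each group. On $U$ there can then be only one group. Thus $W$ is the locus $a_1=\dots=a_n$, $\sum c_i=0$.

This locus is nonempty, as the choice $(c_i)=(1,\dots,1,1-n)$ shows. It has codimension $2n-1$ and is defined by $\dim V$ equations. Krull's height theorem gives $\dim V\ge2n-1$.
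\eop

\begin{prop}\label{prop:sharp}
For $n\ge2$ there are $n$ distinct points of $\plane$ at which $f_0,\dots,f_{2n-2}$ do not interpolate.
\end{prop}

\pf{Proof}
By Proposition \ref{prop:S}(iv) there is a nonzero class in $\HH^1(S,\cO(D-\Theta))$. It defines a vector bundle
\begin{equation}\label{eq:rank2}
0\to\cO(nD)\to E\to L_{n-1}\to0,
\end{equation}
with $\det E=L_{2n-1}$ and $c_2(E)=n$. The class remains nonzero on $D$, because $\HH^1(S,\cO(-\Theta))=0$.

Since $\HH^1(S,\cO(nD))=0$, the sections $f_0,\dots,f_{n-1}$ of $L_{n-1}$ lift to sections $s_0,\dots,s_{n-1}$ of $E$. The section $f_0=1$ generates $L_{n-1}$ on $\plane$, and $f_1=u^{-1}+v$ generates it along $\Theta\cap X$. Hence $s_0$, $s_1$ and the section $1$ of $\cO(nD)$ generate $E$ on $X$.

We claim that $s_{n-1}$ has no zero on $D$. The bundle $L_{n-1}$ comes from $S_1$ and has degree $1$ on $\Gamma$. Its section $f_{n-1}$ is not identically zero on $\Gamma$, as it is not a section of $L_{n-2}$. So the zero scheme of $f_{n-1}$ on $\Gamma$ is a single reduced point $\beta$, which is necessarily a smooth point of $\Gamma$. This is also its zero scheme on $D$. If $s_{n-1}$ vanished at $\beta$, then $s_{n-1}/f_{n-1}$ would split (\ref{eq:rank2}) over $D$. This proves the claim.

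A general section of $E$ therefore has no zero on $D$. As $E$ is globally generated on $X$, its zero scheme $Z$ is finite and reduced and avoids $\Theta$. So $Z$ consists of $c_2(E)=n$ distinct points of $\plane$. The Koszul sequence
$$0\to\cO\to E\to\cI_Z\otimes L_{2n-1}\to0$$
does not split, since $E$ is locally free. By Serre duality, $\HH^1(\cI_Z\otimes L_{2n-2})\ne0$. But $\HH^1(L_{2n-2})=0$, so the map $\HH^0(L_{2n-2})\to\HH^0(\cO_Z)$ is not surjective.
\eop

\pf{Proof of Corollary \ref{cor:det}}
For $0\le m\le n$, let $\Delta_m$ be the sum of the sections $f_{q_1}\wedge\dots\wedge f_{q_n}$ of $\det\taut$, taken over the sequences $0\le q_1<\dots<q_n$ with $\sum(q_i-i+1)=m$. If such a product is nonzero at $I$, then $q_i\ge p_i$ for all $i$. For $m=w(I)$, the only term which is nonzero at $I$ is thus the one with $q_i=p_i$. By Theorem \ref{thm:weight}, the sections $\Delta_0,\dots,\Delta_n$ have no common zero.

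The ideals supported at the origin form a projective variety $B_n$ of dimension $n-1$ (\cite{Br}). It lies in the Grassmannian of quotients of $R/(x,y)^n$, and $\det\taut$ restricts to the Pl\"ucker line bundle. Any $n-1$ sections therefore have a common zero on $B_n$.
\eop

\pf{Proof of Corollary \ref{cor:tau}}
The points $a_i=(x_i(t_0),x_i'(t_0))$ are distinct. Let $I$ be their ideal, and normalize the tau functions by $\tau_i(t_0)=1$. By (\ref{eq:rec}) we have $\tau_i^{(j)}=P_j(x_i,x_i',t)\,\tau_i$, so
$$\tau_i^{(j)}(t_0)=f_j(a_i).$$
The orders at $t_0$ of the nontrivial linear combinations of the $\tau_i$ are therefore $p_1,\dots,p_n$. The order of the Wronskian is $\sum p_i-\binom n2=w(I)$. Every set of $n$ distinct points arises in this way, and the result follows from Theorem \ref{thm:weight}.
\eop

\section{Results for $(\taut)^{\oplus r}$ for general $r$}\label{sec:rank}

In this section $r\ge1$ is arbitrary. The role of the line bundles $L_j$ is played by the twists of the following vector bundle.

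\begin{lemma}\label{lem:F}
There is a vector bundle $F$ on $S$, of rank $r$ and degree $1$, with the following properties.
\begin{itemize}
\item[\rm(i)] $F$ is trivial on $\plane$, and $\chi(F,F)=1$.
\item[\rm(ii)] For $m\ge0$, the bundle $F(mD)$ has no higher cohomology, and $h^0(F(mD))=m+r$.
\item[\rm(iii)] Every nonzero subsheaf of $F^\vee$ has degree at most $-1$.
\end{itemize}
\end{lemma}

The lemma is proved after the theorem.

\pf{Proof of Theorem \ref{thm:rank}}
Put $N=(r+1)n$ and $M=F((N-r)D)$. A trivialization of $M$ on $\plane$ identifies $\HH^0(S,M)$ with a subspace $V\subset R^{\oplus r}$ of dimension $N$. We show that $V$ generates $(\taut)^{\oplus r}$.

Otherwise there are a subscheme $Z\subset\plane$ of length $n$ and a nonzero linear form on $\HH^0(M|_Z)$ which vanishes on $V$. Use the sequence (\ref{eq:serre}) with $M$ in place of $L$ and $M|_Z$ in place of $\cO_Z$. It provides a class in
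$$\Ext^1(\cI_Z\otimes M,\omega_S)=\Ext^1(\cI_Z,G),\qquad G=M^\vee(-D),$$
whose restriction to $\plane$ is nonzero. Let
\begin{equation}\label{eq:extr}
0\to G\to E\to\cI_Z\to0
\end{equation}
be the corresponding extension. The sheaf $E$ is torsion-free of degree $-1$.

We claim that every nonzero subsheaf $E'\subset E$ has degree at most $-1$. The image of $E'$ in $\cI_Z$ has degree at most $0$. If $E'\cap G\ne0$, the claim follows from Lemma \ref{lem:F}(iii). Suppose that $E'\cap G=0$ and $\deg E'=0$. Then $E'$ maps isomorphically onto an ideal sheaf $\cI_W(-C)$, with $W$ finite, $C$ effective and $C\cdot D=0$. By Proposition \ref{prop:S}(ii), $C$ is supported on $D$. So (\ref{eq:extr}) splits on $\plane\setminus W$. Since $G$ is locally free, a retraction $E\to G$ defined on $\plane\setminus W$ extends to $\plane$. This contradicts the choice of the extension, and proves the claim.

It follows that the quotients of $E$ of smaller rank have degree at least $0$. Lemma \ref{lem:simple}, with $c=-1$, gives $\chi(E,E)\le1$. On the other hand, by Lemma \ref{lem:F},
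\begin{align*}
\chi(E,E)&=\chi(G,G)+\chi(\cI_Z,\cI_Z)+\chi(\cI_Z\otimes M(D))+\chi(\cI_Z\otimes M)\\
&=1+(1-2n)+(N+1-rn)+(N-rn)=3 .
\end{align*}
This contradiction shows that $e_r(n)\le(r+1)n$.

For the lower bound we use the variety of linear forms considered in \cite{BJJM} and \cite{JK}. In the projective space of linear forms on $(R/(x,y)^n)^{\oplus r}$, let $\Sigma$ be the set of forms which vanish on $I^{\oplus r}$ for some $I\in B_n$. It is the image of a projective bundle over $B_n$, so it is closed.

The ideals $I=(x^n,\,y-c_1x-\dots-c_{n-1}x^{n-1})$ form a family of dimension $n-1$ in $B_n$. Consider a form on $(R/I)^{\oplus r}$ whose first component is nonzero on $x^{n-1}$. It determines $I$, as the largest ideal contained in the kernel of that component. Hence
$$\dim\Sigma\ge(n-1)+(rn-1).$$
If a space $V$ generates $(\taut)^{\oplus r}$, its elements define linear equations with no common zero on $\Sigma$. Therefore $\dim V\ge\dim\Sigma+1\ge(r+1)n-1$.
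\eop

\pf{Proof of Lemma \ref{lem:F}}
By Proposition \ref{prop:S}(iv), the space $\Ext^1(\cO(\Theta),\cO(iD))$ restricts to a subspace of dimension $i$ of $\HH^1(X,\cO(-\Theta))$. We can therefore choose classes $\epsilon_i$ in these spaces, for $i=1,\dots,r-1$, whose restrictions to $X$ are linearly independent. They define a vector bundle
$$0\to\bigoplus_{i=1}^{r-1}\cO(iD)\to F\to\cO(\Theta)\to0 .$$
This sequence splits on the affine open set $\plane$, so $F$ is trivial there. Lemma \ref{lem:chi}, with $n=0$ and $m_i=i$, gives $\chi(F,F)=1$. This proves (i). Assertion (ii) follows from Proposition \ref{prop:S}(iii) and (\ref{eq:RR}).

Let $G'\subset F^\vee$ be a nonzero subsheaf. The image $Q$ of the dual map $F\to G'^\vee$ is a nonzero torsion-free quotient of $F$, and $G'^\vee/Q$ is a torsion sheaf. By Proposition \ref{prop:stable}, applied with $Z$ empty, we get $-\deg G'\ge\deg Q\ge1$. This proves (iii).
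\eop

\begin{rem}
{\rm It remains to decide whether $i(n)$ and $e(n)$ equal $2n-1$ or $2n$ for $n\ge6$. By Proposition \ref{prop:sharp}, the value $2n-1$ cannot be obtained by omitting the last of our polynomials. Our argument also needs characteristic zero. In characteristic $p$ the function $(1-h^{-1})^p$ is regular at the cusp, and the proof of Proposition \ref{prop:S}(ii) fails.}
\end{rem}

\end{document}
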